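# Least-area disks in Riemannian three-manifolds are locally embedded at a $C^1$ boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gao recently proved that least-area disks spanning $C^{1,\alpha}$ Jordan curves in $\mathbb R^3$ have no boundary branch points. We remove both the Hölder condition and the Euclidean structure. A least-area disk in a Riemannian three-manifold is locally embedded up to the boundary wherever the boundary curve is $C^1$, or merely a Lipschitz graph with small constant. If the tangent of the curve is Dini continuous, the disk is a $C^1$ conformal immersion up to the boundary. A local version excludes true boundary branch points for local minimizers of any topological type, also with prescribed mean curvature.

## 1. Introduction

Let $N$ be a smooth Riemannian three-manifold, complete and homogeneously regular as in Morrey's existence theorem [Mo]. Examples are $\mathbb R^3$ and all closed three-manifolds. Given a Jordan curve $\Gamma\subset N$, consider the maps in $C^0(\overline{\mathbb D},N)\cap W^{1,2}$ whose trace parametrizes $\Gamma$ weakly monotonically. A *least-area disk* is a weakly conformal map of least area in this class. These are the energy minimizers of Douglas, Radó and Morrey.

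### Previous results

We use the following theorem of Osserman [O], Gulliver [G] and Alt [A]. The Riemannian case is in [G, §8].

**Interior theorem.** *A least-area disk in $N$ is an immersion on the open disk.*

Boundary branch points were excluded for real analytic data by Gulliver–Lesley [GL]; see White [W1] for higher codimension. The best result without analyticity is due to Gao [Ga]: *if $N=\mathbb R^3$ and $\Gamma$ is $C^{1,\alpha}$ with $0<\alpha<1$, every least-area disk is a $C^{1,\alpha}$ conformal immersion of the closed disk.* Guo [Guo] has begun a different treatment of $C^\infty$ curves in $\mathbb R^3$.

Gao also gives a planar $C^1$ curve for which the derivative of the minimizer vanishes at a boundary point. That map is injective, so only its parametrization degenerates. The example leaves open whether the surface itself can branch at a $C^1$ boundary. Gao's proof does not decide this, because it needs two sheets that approach each other like $r^{1+\delta}$ at distance $r$ from the branch point. It also uses the exact form of the Euclidean area integrand.

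### New results

Call $\Gamma$ *$\varepsilon$-flat* at a point if, in some coordinates centered there with $g_{ij}(0)=\delta_{ij}$, it is locally a graph $\{(s,\gamma(s))\}$ with $\operatorname{Lip}\gamma\le\varepsilon$. A regular $C^1$ curve is $\varepsilon$-flat at every point for every $\varepsilon>0$. It is *Dini-smooth* if $\gamma'$ has a modulus of continuity $\varpi$ with $\int_0^1\varpi(t)\,dt/t<\infty$.

Near a point $p\in\partial\mathbb D$ we use a conformal coordinate $z=x+iy$ in which $p=0$ and the domain is the upper half-plane $\mathbb H$. Write $D_\rho^+=\{z\in\mathbb H:|z|<\rho\}$. Norms are Euclidean norms in these coordinates.

**Theorem A.** *There are absolute constants $\varepsilon_0,C_0>0$, with $C_0\varepsilon_0<1$, such that the following holds. Let $u$ be a least-area disk in $N$ spanning $\Gamma$, and let $\Gamma$ be $\varepsilon$-flat at $u(p)$, where $0<\varepsilon\le\varepsilon_0$. Then for some $\rho,c>0$:*

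1. *$du\neq0$ and $y|\nabla^2u|\le C_0\varepsilon|\nabla u|$ in $D^+_\rho$.*
2. *$u$ embeds the closed half-disk $\overline{D_\rho^+}$, and on it*
$$c|z-z'|^{1+C_0\varepsilon}\le|u(z)-u(z')|\le c^{-1}|z-z'|^{1-C_0\varepsilon}.$$
3. *If $\Gamma$ is $C^1$ near $u(p)$, then as $r\to0$ the maps $u(r\,\cdot)/(r|u_x(ir)|)$ subconverge, locally uniformly on $\overline{\mathbb H}$, to linear isometric embeddings. Thus every blow-up is a half-plane covered once.*
4. *If $\Gamma$ is Dini-smooth near $u(p)$, then $u$ is a $C^1$ conformal immersion of $\overline{D^+_\rho}$.*

In particular, **every least-area disk spanning a $C^1$ Jordan curve in $N$ is locally an embedding on the closed disk. If the curve is Dini-smooth, it is a $C^1$ conformal immersion of the closed disk.**

Gao's theorem is the case $N=\mathbb R^3$, $\varpi(t)=Ct^\alpha$ of part 4, combined with Kinderlehrer's $C^{1,\alpha}$ estimate [K]. Gao's example shows that the Dini condition cannot be dropped from part 4. The planar corners $z\mapsto z^{1\pm\varepsilon}$ show that the exponents in part 2 are optimal up to the value of $C_0$.

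Theorem A follows from a local result. Let $g$ be a smooth metric and $\omega$ a smooth 2-form near $0\in\mathbb R^3$, with $g(0)=I$. Put
$$\mathcal F(v)=\operatorname{Area}_g(v)+\int v^*\omega .$$
Critical surfaces of $\mathcal F$ have mean curvature prescribed by $d\omega$. In conformal parameters their equation has the form
$$u_{z\bar z}=\mathcal Q(u)(u_z,u_{\bar z}),\tag{1.1}$$
where $\mathcal Q(u)$ is complex bilinear and smooth in $u$. Consider three hypotheses.

- **(H1)** $u\in C^0(\overline{D_1^+},\mathbb R^3)\cap W^{1,2}$ has $u(0)=0$ and is a nonconstant, smooth, weakly $g$-conformal solution of (1.1) in $D_1^+$.
- **(H2)** On $(-1,1)$, $u^1$ is monotone and $(u^2,u^3)=\gamma(u^1)$, where $\operatorname{Lip}\gamma\le\varepsilon$.
- **(H3)** $u$ minimizes $\mathcal F$ among the continuous $W^{1,2}$ maps that have the same boundary values and are sufficiently close to $u$ in $C^0$.

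**Theorem B.** *Assume (H1)–(H3) with $0<\varepsilon\le\varepsilon_0$. Then one of the following holds.*

*(a) Conclusions 1–4 of Theorem A hold.*

*(b) The origin is a false branch point: there are disjoint open sets $U_1,U_2$ accumulating at $0$ and an orientation-preserving diffeomorphism $\pi:U_1\to U_2$ with $u\circ\pi=u$. Moreover, there is a continuous $W^{1,2}$ map $v$ with the boundary values of $u$, with $\mathcal F(v)=\mathcal F(u)$ and $|\nabla v|^2\le \mathrm{const}\cdot|v_x\wedge v_y|$ a.e., that is not locally injective at some interior point.*

Since Theorem B is local, it applies to minimizers of any topological type, orientable or not, and to minimizers in a homotopy class. In this generality (b) can occur, as the planar map $z\mapsto z^3$ shows.

### Method

At a branch point the surface contains an almost flat sector of angle $3\pi$, and hence two overlapping sheets. As in Osserman's and Gao's arguments, we reglue the sheets crosswise along a slit ending at an interior point $b$. Let $J(b)$ be the least possible change of area after this operation, to second order in the separation of the sheets. Relaxing over the *whole* $3\pi$-sector gives the exact equation
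$$\Delta J=\frac{|\nabla J|}{3\operatorname{Im}b}.$$
Its solution $(\operatorname{Im}b)^{4/3}$ corresponds to a separation of order $r^{2/3}$. This is the rate for half of Enneper's surface, which minimizes area [W2]. At an $\varepsilon$-flat boundary the separation is $O(r^{1-C\varepsilon})$. The gap between $2/3$ and $1$ permits a blow-up argument that tolerates a rough boundary, ambient curvature and a nonconvergent tangent plane. The constant $\varepsilon_0$ comes from this compactness argument and is not explicit.

The derivative formula behind the equation is of Rauch type [R]. Guo [Guo] also computes the gradient and Laplacian of an energy excess with respect to critical values, and uses them in weighted integral estimates. The reduction of case (b) to the interior theorem is Gao's.

## 2. The order of a boundary point

This section does not use minimality. Here $C$ denotes absolute constants, while $C_u$ may depend on all the data. We shrink the half-disk whenever convenient.

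**Proposition 2.1.** *There are absolute constants $\varepsilon_1,C_1>0$ with the following property. If (H1) and (H2) hold with $0<\varepsilon\le\varepsilon_1$, there are an integer $q\ge1$ and $\rho>0$ such that $\Psi=z^{1-q}u_z$ has no zeros in $D_\rho^+$ and*
$$y|\nabla\Psi|\le C_1\varepsilon|\Psi|.\tag{2.1}$$
*If $\gamma'$ is Dini continuous, $\Psi$ extends continuously and without zeros to $\overline{D_\rho^+}$.*

*Proof.* We may assume that $u^1$ is nondecreasing on the diameter and that $|g(u)-I|\le\varepsilon$.

**Step 1. Gradient bounds.** Put $u'=(u^2,u^3)$ and $v=u'-\gamma(u^1)$, so that $v=0$ on the diameter. Conformality gives $|u^1_z|^2\le|u'_z|^2+\varepsilon|u_z|^2$. Also $|\nabla v-\nabla u'|\le\varepsilon|\nabla u|$. Hence
$$\tfrac13|\nabla u|\le|\nabla v|\le2|\nabla u|.$$

Let $\mathcal D(r)$ be the integral of $|\nabla u|^2$ over the half-disk of radius $r$ about a real point near $0$. Let $v_0$ be harmonic in that half-disk, with the boundary values of $v$. Testing (1.1) with $v-v_0$ gives
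$$\int|\nabla(v-v_0)|^2=\int\nabla v\cdot\nabla(v-v_0)\le\big(C_u\sup|v-v_0|+C\varepsilon\big)\mathcal D(r).$$
Near $0$ the right side is at most $C\varepsilon\mathcal D(r)$, by continuity of $v$. Odd reflection of $v_0$ then gives $\mathcal D(\theta r)\le C(\theta^2+\varepsilon)\mathcal D(r)$ for $0<\theta<1$.

Choose $\theta$ and then $\varepsilon_1$ so that this factor is at most $\theta^{7/4}$. Iteration yields $\mathcal D(r)\le C_ur^{7/4}$. The interior small-energy estimate for (1.1) (see [SU]) and Schauder estimates now give
$$|\nabla^ju|\le C_{u,j}\,y^{7/8-j}\qquad(j\ge1).\tag{2.2}$$
In particular $u$ is Hölder continuous up to the diameter.

**Step 2. Boundary values.** By (2.2), $\Delta u\in L^3$. Thus $u=u_0+u_1$, where $u_0$ is harmonic and the Newtonian potential $u_1$ is $C^1$ in the plane.

The trace of $u_0$ has bounded variation on an interval $I$ about $0$. Differentiating its Poisson integral and shrinking $I$, we see that $\int_I|u_x(x+iy)|\,dx$ stays bounded as $y\to0$. By conformality the same holds for $u_y$, and so for the holomorphic map $F=\partial_zu_0$.

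By the local form of the F. and M. Riesz theorem (see [D]), $F(\cdot+iy)$ converges a.e. and in $L^1_{\rm loc}(I)$. Shrink $I$ again. By Schwarz reflection, $F$ differs near $0$ from the Poisson integral of $1_IF$ by a function that is harmonic across $I$.

It follows that the trace of $u$ is absolutely continuous, with derivative the boundary value of $u_x$. By (H2) and conformality, a.e. on $I$,
$$u_x=u^1_x\,\tau,\qquad u^1_x\ge0,\qquad g(u_y,\tau)=0,\tag{2.3}$$
where $\tau$ is measurable and $|\tau-e_1|\le\varepsilon$. If $\gamma$ is $C^1$, we take $\tau=(1,\gamma'(u^1))$.

In particular $|u^1_y|\le C\varepsilon u^1_x$. So the boundary values of $u^1_z$ lie in the convex cone $\{|\arg|\le\pi/8\}$. By the Poisson representation, $F^1+C_u$ takes values in this cone near $0$, for a large constant $C_u$. There
$$|F^1+C_u|^2\le\sqrt2\,\operatorname{Re}\,(F^1+C_u)^2 .$$
A nonnegative harmonic function has locally integrable boundary values, so $u^1_x\in L^2$ near $0$. Since $|\nabla u|\le Cu^1_x$ on $I$, the Poisson representation shows that $u_z(\cdot+iy)$ converges in $L^2$ near $0$.

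**Step 3. A holomorphic frame.** Put $f=(u^1_z,iu^2_z,iu^3_z)$. By (1.1) and (2.2), $f_{\bar z}=Af$ with $|\nabla^jA|\le C_{u,j}y^{-1/8-j}$. Extend $A$ by zero outside a small half-disk, so that its $L^4$ norm is small.

The Cauchy transform and the contraction principle give a matrix function $K\in W^{1,4}_{\rm loc}\subset C^{1/2}_{\rm loc}$ with $K_{\bar z}=-KA$ and $|K-I|\le\varepsilon$. Interior estimates give $y|\nabla K|\le C_uy^{1/2}$. The map $\Phi=Kf$ is holomorphic and has $L^2$ boundary values near $0$.

The conditions $u_x\in\mathbb R\tau$ and $g(u_y,\tau)=0$ confine $\Phi(x)$ to a real three-dimensional subspace of $\mathbb C^3$. This subspace depends smoothly on $(\tau,g,K)$ and equals $\mathbb R^3$ at $(e_1,I,I)$. Hence
$$\operatorname{Im}\Phi=B(x)\operatorname{Re}\Phi\quad\text{a.e. near }0,\tag{2.4}$$
with a real matrix $B$ satisfying $|B|\le C\varepsilon$. Extend $B$ to $\mathbb R$ using a cutoff. If $\gamma'$ is Dini continuous, so is $B$, because $u$ and $K$ are Hölder continuous.

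**Step 4. The adjoint boundary problem.** Let $H^2$ be the Hardy space of the disk, transplanted to $\mathbb H$ by a Möbius map. Let $\mathcal S$ be the real vector space of $\mathbb C^3$-valued $m\in H^2$ with
$$\operatorname{Im}m=-B^T\operatorname{Re}m\quad\text{a.e. on }\mathbb R.$$

Fix $z_0=x_0+iy_0\in\mathbb H$. Let $\|\cdot\|$ be the $L^2$ norm for harmonic measure at $z_0$. Let $\mathcal H$ be the conjugation operator normalized at $z_0$; it has norm $1$. The elements of $\mathcal S$ with $\operatorname{Re}m(z_0)=a$ correspond to the solutions of
$$\operatorname{Re}m=a+\mathcal H(B^T\operatorname{Re}m).$$
For each $a\in\mathbb R^3$ there is exactly one solution, and $\|m-a\|\le C\varepsilon|a|$. Thus $\dim\mathcal S=3$.

Let $M$ be a matrix whose rows form a basis of $\mathcal S$. For each $z_0$ we have $M=TM_0$, where $T$ is a constant invertible real matrix and $\|M_0-I\|\le C\varepsilon$. So $M(z_0)$ is invertible, and Cauchy's estimate gives
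$$y_0|M^{-1}M'|(z_0)=y_0|M_0^{-1}M_0'|(z_0)\le C\varepsilon.\tag{2.5}$$
By integration, $|M|+|M^{-1}|\le C_uy^{-C\varepsilon}$ near $0$.

The product $M\Phi$ attains its boundary values in $L^1$ near $0$, and these are real by (2.4). It therefore extends holomorphically across the diameter. It is not identically zero, by unique continuation for (1.1). Write $M\Phi=z^{q-1}\Theta$, with $\Theta$ holomorphic and $\Theta(0)\ne0$. Then
$$z^{1-q}f=K^{-1}M^{-1}\Theta .$$
Differentiating gives
$$y|\nabla\Psi|\le\big(C\varepsilon+C_uy^{1/2}+C_uy^{1-C\varepsilon}\big)|\Psi|,$$
which proves (2.1).

Suppose finally that $B$ has a bounded Dini modulus $\varpi$. For $m\in\mathcal S$, the imaginary part of $(I-iB(x_0)^T)^{-1}m$ is at most $C|B-B(x_0)||m|$ on $\mathbb R$. Hence (2.5) improves to
$$y_0|M^{-1}M'|(z_0)\le C\|B-B(x_0)\|\le C\sum_{j\ge0}2^{-j/2}\varpi(2^jy_0).$$
The right side is integrable against $dy_0/y_0$ on $(0,1)$. Integrating along vertical lines shows that $M$ and $M^{-1}$ converge locally uniformly as $y\to0$. This proves the last assertion. ∎

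**Lemma 2.2.** *If $\varepsilon_1$ is small enough, then $q\neq2$. If $q=1$, conclusions 1–4 of Theorem A hold.*

*Proof.* Take distinct $z,z'\in\overline{\mathbb H}$ near $0$, and put $l=|z-z'|$ and $z_*=z+il$. Join $z$ to $z'$ by the polygon $\lambda$ through $z+il$ and $z'+il$.

By (2.1), $|\Psi-\Psi(z_*)|\le(e^{C_1\varepsilon d}-1)|\Psi(z_*)|$, where $d$ is the hyperbolic distance to $z_*$. On the middle side of $\lambda$ we have $d\le1$. At height $s$ above $z$ or $z'$ we have $d\le1+\log(l/s)$. Hence
$$\int_\lambda|\Psi-\Psi(z_*)|\,ds\le C\varepsilon\,l\,|\Psi(z_*)|.\tag{2.6}$$

If $q=2$, this gives $u(\pm r)=r^2\operatorname{Re}\Psi(ir)+O(\varepsilon r^2|\Psi(ir)|)$. Conformality gives $|\operatorname{Re}\Psi|\ge|\Psi|/2$. But (H2) implies $|u(r)-u(-r)|\ge|u(r)|/2$. These statements are incompatible for small $\varepsilon$.

If $q=1$, then (2.1) is conclusion 1, and (2.6) gives
$$|u(z')-u(z)-du(z_*)(z'-z)|\le C\varepsilon\,l\,|du(z_*)|.\tag{2.7}$$
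The linear map $du(z_*)$ is $g$-conformal. By (2.1), $C_u^{-1}l^{C\varepsilon}\le|du(z_*)|\le C_ul^{-C\varepsilon}$. Conclusion 2 follows.

If $\gamma$ is $C^1$, rotate so that $\gamma'(0)=0$. Proposition 2.1 then applies with every $\varepsilon>0$. The integer $q$ does not change, since it is determined by $|u_z(iy)|=y^{q-1+O(\varepsilon)}$. So (2.1) and (2.7) hold with arbitrarily small $\varepsilon$ near $0$, which gives conclusion 3. Conclusion 4 is the last assertion of Proposition 2.1. ∎

## 3. The linear problem

Fix $\kappa=1/50$. In the plane with coordinate $\xi=x+iy$, let
$$\mathcal C=\{y>\kappa|x|\},\qquad\mathcal C'=\{y>1+2\kappa|x|\}.$$
Fix a smooth cutoff $\chi$ that equals $1$ on $\mathcal C'$, is supported in $\{y\ge\frac12+\frac32\kappa|x|\}$, and satisfies $|\nabla^j\chi|\le C_j|\xi|^{-j}$.

A *model surface* $\Sigma$ is one of the following surfaces spread over the $\xi$-plane.

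- **Type I:** the sector $\{\xi_0+\varrho e^{i\vartheta}:\varrho>0,\ 0<\vartheta<3\pi\}$, where $\operatorname{Im}\xi_0\le0$.
- **Type II:** the disjoint union $\mathbb C\sqcup\mathbb H$. In this case we put $\xi_0=0$.

In both cases $\Sigma$ has two *sheets* over the half-plane $\xi_0+\mathbb H\supset\mathcal C$. We number them in either order. For $b\in\mathcal C'$, cut both sheets along the ray $b+i[0,\infty)$, reglue them crosswise, and omit the branch point over $b$. Call the resulting surface $\Sigma_b$.

**Proposition 3.1.** *Let $h\not\equiv0$ be harmonic in $\mathcal C$, with $|h|\le(y-\kappa|x|)^{-7/8}$. Let $k$ equal $\chi h$ on the second sheet and $0$ elsewhere on $\Sigma$. Then there are $b\in\mathcal C'$ and $\psi\in C_c^\infty(\Sigma_b)$ such that*
$$\mathcal I_b(\psi):=\frac12\int_\Sigma|\nabla k|^2+\int\psi\,\Delta k+\frac12\int_{\Sigma_b}|\nabla\psi|^2<0 .$$

*Proof.* Put $J(b)=\inf_\psi\mathcal I_b(\psi)$, and suppose that $J\ge0$ on $\mathcal C'$.

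Interior estimates give $|\nabla^jk|\le C_j|\xi|^{-7/8-j}$. Let $\Omega$ be the complement in $\Sigma$ of the two copies of $\overline{\mathcal C'}$. It is contained in every $\Sigma_b$. The finite measure $\mu=\Delta k\,dx\,dy$ is carried by $\Omega$.

**Step 1. An upper bound.** Let $\varphi_T$ be a standard cutoff, equal to $1$ for $|\xi|\le T/4$ and $0$ for $|\xi|\ge T/2$. Then $\varphi_Tk\in C_c^\infty(\Sigma_{iT})$, and integration by parts gives
$$J(iT)\le\mathcal I_{iT}(\varphi_Tk)=\frac12\int|\nabla(k-\varphi_Tk)|^2\le CT^{-7/4}.\tag{3.1}$$

**Step 2. Uniformization.** Put $w=-1/(\xi-\xi_0)$ in type I and $w=\xi$ in type II. Let $\beta\in\mathbb H$ be the $w$-coordinate of $b$.

The reglued sheets form the double cover of $\mathbb H$ branched at $\beta$. Its boundary consists of two copies of $\mathbb R$. The rest of $\Sigma_b$ is a lower half-plane attached along one of them. This is clear in type II. In type I, the lower half-plane is attached to the negative axis of one sheet and the positive axis of the other. The crosswise gluing joins these two half-axes into one line.

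The same surface comes from the cubic
$$P_\beta(z)=z^3+3t^2z+a,\qquad\text{where }\beta=a+2it^3,\quad a\in\mathbb R,\ t>0 .$$
Indeed, its only critical point in $\mathbb H$ is $it$, with critical value $\beta$. The preimage of $\mathbb R$ in $\mathbb H$ is the hyperbola $(\operatorname{Im}z)^2=3(\operatorname{Re}z)^2+3t^2$. The region below the hyperbola covers $\mathbb H$ twice, and the region above it covers the lower half-plane once. So $w=P_\beta(z)$ identifies $\Sigma_b$ conformally with $\mathbb H$ minus at most two points.

Transplanted to the unit disk, $\mu$ has a density in $L^{3/2}$. In type I the density is $O(|w|^{-9/8})$ near the two points over $w=0$, where $w$ is a local coordinate, and is bounded elsewhere. In type II it is bounded.

Points have zero capacity, so $C_c^\infty(\Sigma_b)$ is dense in $W_0^{1,2}$ of the disk. Therefore
$$J(b)=\frac12\int|\nabla k|^2-\frac12\iint G_b\,d\mu\,d\mu,\qquad G_b=\frac1{4\pi}\log\frac{(z-\bar z')(\bar z-z')}{(z-z')(\bar z-\bar z')}.\tag{3.2}$$
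The minimizer in $W^{1,2}_0$ is $\psi_b=-\int G_b\,d\mu$, and
$$\mathcal I_b(\psi)-J(b)=\frac12\int|\nabla(\psi-\psi_b)|^2.\tag{3.3}$$

**Step 3. The equation for $J$.** Fix a point of $\Omega$. Its coordinate $z$ is a simple root of $P_\beta(z)=w$ and depends smoothly on $\beta$. From $a=(\beta+\bar\beta)/2$ and $t^3=(\beta-\bar\beta)/(4i)$ we get
$$\partial_{\bar\beta}t=\frac{i}{12t^2},\qquad\partial_\beta P_\beta=\frac{z+it}{2it},\qquad\partial_{\bar\beta}P_\beta=-\frac{z-it}{2it}.$$
Since $P_\beta'(z)=3(z-it)(z+it)$, it follows that
$$\partial_\beta z=\frac{i}{6t(z-it)},\qquad\partial_{\bar\beta}z=\frac{-i}{6t(z+it)}.$$
Consequently,
$$\partial_\beta\log(z-z')=\frac{-i}{6t(z-it)(z'-it)},\qquad\partial_{\bar\beta}\,\frac{t^{-1/2}}{z-it}=-\frac{i}{24t^3}\,\frac{t^{-1/2}}{z+it}.$$
These formulas also hold with $\bar z$ or $\bar z'$ in place of $z$ or $z'$, because $P_\beta$ has real coefficients. Define
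$$E=t^{-1/2}\Big(\frac1{z-it}-\frac1{\bar z-it}\Big).$$
For distinct $p,p'\in\Omega$ we obtain
$$\partial_\beta G_b(p,p')=\frac{i}{24\pi}E(p)E(p'),\qquad\partial_{\bar\beta}E=\frac{i}{12\operatorname{Im}\beta}\,\overline E.\tag{3.4}$$

For $b$ in a compact subset of $\mathcal C'$, the function $E$ and its $\beta$-derivatives are bounded on $\Omega$. We may therefore differentiate (3.2) under the integral sign. With $m=\int E\,d\mu$, this gives
$$\partial_\beta J=-\frac{i\,m^2}{48\pi},\qquad\partial_{\bar\beta}\partial_\beta J=\frac{|m|^2}{288\pi\operatorname{Im}\beta}.$$
Hence $3(\operatorname{Im}\beta)\,\Delta_\beta J=|\nabla_\beta J|$. This equation is invariant under hyperbolic isometries. In the variable $b$ it reads $3\operatorname{Im}(b-\xi_0)\,\Delta J=|\nabla J|$. In particular,
$$0\le\Delta J\le\frac{|\nabla J|}{3\operatorname{Im}b}\quad\text{in }\mathcal C'.\tag{3.5}$$

**Step 4. $J$ is positive.** Otherwise $J\equiv0$, by (3.5) and the strong maximum principle. Then $m\equiv0$, and (3.4) shows that $\psi_b|_\Omega$ does not depend on $b$. Letting $T\to\infty$ in (3.1) and (3.3) gives $\nabla\psi_b=\nabla k$ on $\Omega$.

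Fix $b$. On each slit copy of $\mathcal C$, the function $\psi_b-k$ is harmonic and its gradient vanishes on an open subset. So it is constant there. Thus $\psi_b$ is constant on the first slit copy of $\mathcal C'$. The part of $\Sigma_b$ over $\mathcal C'$ is connected, and $\psi_b$ is harmonic on it. Hence $\psi_b$ is also constant on the second copy, and so $h$ is constant. Its decay forces $h\equiv0$, contrary to assumption.

**Step 5. A barrier.** Use the coordinate $-1/b=x+iy$, and write $r=|x+iy|$. Inequality (3.5) keeps its form: $\Delta J\le|\nabla J|/(3y)$. The function $J$ is defined and positive on the sector
$$V=\{y\ge3\kappa r,\ 0<r\le1/100\}.$$

Put $s=y-3\kappa r$ and $v=s^{3/2}$. We have $1-3\kappa\le|\nabla s|\le1+3\kappa$, $\Delta s=-3\kappa/r$ and $s\le y\le r$. In the interior of $V$, therefore,
$$s^{1/2}\Big(\Delta v-\frac{|\nabla v|}{3y}\Big)\ge\frac34(1-3\kappa)^2-\frac92\kappa-\frac12(1+3\kappa)\ge\frac14-\frac{21}2\kappa>0 .$$

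Choose $c>0$ with $cv\le J$ on the arc $r=1/100$. The function $v$ vanishes on the sides of $V$ and tends to $0$ at the vertex. So if $J-cv$ were negative somewhere, it would have an interior minimum. At that point $\nabla J=c\nabla v$ and $\Delta J\ge c\Delta v>|\nabla J|/(3y)$, which is impossible.

Hence $J\ge cv$. In the original variable this gives $J(iT)\ge c'T^{-3/2}$ for large $T$, with $c'>0$. This contradicts (3.1). ∎

## 4. Almost flat sectors of angle $3\pi$

Let $S_\rho=\{(r,\theta):0<r<\rho,\ 0<\theta<3\pi\}$, with local coordinate $w=re^{i\theta}$ and metric $|dw|$. Its completion $\overline S_\rho$ is a closed disk. Over each $w\in\mathbb H$ with $|w|<\rho$ lie two points: $w^{(1)}$ with $\theta<\pi$, and $w^{(2)}$ with $\theta>2\pi$.

We first record the cut-and-paste construction.

**Lemma 4.1.** *Cut both sheets of $S_\rho$ along the image of a vertical ray $\zeta_0+i[0,\infty)$ under $w=-1/\zeta$, where $\zeta_0\in\mathbb H$ and $|\zeta_0|>1/\rho$. Reglue crosswise and let $\widetilde S$ be the completion. Then there is an orientation-preserving bi-Lipschitz map $\overline S_\rho\to\widetilde S$ that is the identity on the boundary.*

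*Proof.* Put $\beta=-1/\zeta_0$. By Step 2 above, $\widetilde S$ is $\{z\in\overline{\mathbb H}:|P_\beta(z)|\le\rho\}$ with the metric $|dP_\beta|$. This is a closed disk, because both critical values of $P_\beta$ have modulus less than $\rho$. One of its two points over $w=0$ is interior, and the other joins the two radial edges.

Both $\overline S_\rho$ and $\widetilde S$ are flat disks with piecewise smooth boundary and finitely many cone points and corners, all of positive angle. Rescaling the angle at these points shows that each is bi-Lipschitz equivalent to $\overline{\mathbb D}$. The identification of their boundaries preserves length. It therefore induces a bi-Lipschitz map of the unit circle, which we extend radially. ∎

**Proposition 4.2.** *There is an absolute constant $\eta_0>0$ with the following property. Let $X\in C^0(\overline S_\rho,\mathbb R^3)\cap W^{1,2}$, with $X(0)=0$, be a $g$-conformal immersion of $S_\rho$ that solves (1.1) and minimizes $\mathcal F$ in the sense of (H3). Suppose that*
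$$|\nabla^2X|\le\frac{\eta_0}{r\sin(\theta/3)}\,|\nabla X|.\tag{4.1}$$
*Then there are $R>1/\rho$ and a bi-Lipschitz homeomorphism $\Pi$ of $\overline S_\rho$, smooth in $S_\rho$ and equal to the identity on the boundary, such that*
$$X(\Pi(w^{(1)}))=X(\Pi(w^{(2)}))\qquad\text{whenever }-1/w\in iR+\mathcal C .$$

*Proof.* Suppose that $X_n,g_n,\omega_n$ are counterexamples satisfying (4.1) with constants $\eta_n\to0$. We pass to subsequences without comment. Constants $C$ are independent of $n$.

**Step 1. Normalization.** Subtracting a constant form from $\omega_n$ changes $\mathcal F_n$ by a quantity that depends only on boundary values. So we may assume $\omega_n(0)=0$. Now dilate the target, restrict to a smaller sector, and dilate the domain. This arranges that:

- $g_n\to I$ and $\omega_n\to0$ smoothly on the unit ball $B_1$;
- $X_n$ is defined on $\overline S_n$ and takes values in $B_{1/n}$;
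- $X_n$ minimizes $\mathcal F_n$ among continuous $W^{1,2}$ maps into $B_1$ with its boundary values.

Put $\ell_n(r)=r|\partial_rX_n(r,\pi/2)|$. Integrating (4.1) along the ray $\theta=\pi/2$ gives $X_n(r,\pi/2)=r\,\partial_rX_n(r,\pi/2)+O(\eta_n\ell_n(r))$, and
$$\ell_n(r)\le C/n,\qquad\ell_n(r)\le C_n\,r^{1-C\eta_n}.\tag{4.2}$$
By (4.1), conformality and elliptic estimates for (1.1), every sequence $r_n\in(0,4]$ has a subsequence along which
$$X_n(r_nw)/\ell_n(r_n)\to L(w)\quad\text{in }C^\infty_{\rm loc}(S_\infty),\tag{4.3}$$
where $L:\mathbb C\to\mathbb R^3$ is a linear isometry.

**Step 2. The separation of the sheets.** Let $\nu_n(w)$ be the Euclidean unit normal of $X_n$ at $w^{(1)}$. The limit in (4.3) is the same on both sheets. So for large $n$ the implicit function theorem gives unique small functions $\sigma_n,h_n$ on $\{\operatorname{Im}w>\frac\kappa2|\operatorname{Re}w|,\ |w|<4\}$ with
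$$X_n\big((w+\sigma_n(w))^{(2)}\big)=X_n(w^{(1)})+h_n(w)\nu_n(w).$$
Uniformly in $w$, as $n\to\infty$, they satisfy
$$|w|^{j-1}|\nabla^j\sigma_n|\to0,\qquad\frac{|w|^j|\nabla^jh_n|}{\ell_n(|w|)}\to0,\qquad|w|^{j+1}|\nabla^{j+1}\nu_n|\to0\qquad(j\ge0).\tag{4.4}$$

Multiply $\sigma_n$ by fixed angular and radial cutoffs that equal $1$ on $\overline{\mathcal C}\cap\{|w|\le2\}$. Adding the result to the identity on the second sheet defines a bi-Lipschitz homeomorphism $\Pi_n$ of $\overline S_n$. Replace $X_n$ by $X_n\circ\Pi_n$. This preserves minimality and (4.3), and now
$$X_n(w^{(2)})=X_n(w^{(1)})+h_n\nu_n\quad\text{on }\mathcal C\cap\{|w|\le2\}.\tag{4.5}$$

Let $\mathcal E_n$ be the Euler–Lagrange operator of $\mathcal F_n$ on immersions. Both $0$ and $h_n$ solve the scalar equation
$$\nu_n\cdot\mathcal E_n\big(X_n(w^{(1)})+h\nu_n\big)=0 .$$
Under the rescaling in (4.3), this equation converges smoothly to the minimal surface equation, and $h_n$ converges smoothly to $0$.

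Subtract the two equations and pass to the coordinate $\zeta=-1/w$, which preserves $\mathcal C$. We obtain a linear equation
$$a_n^{ij}\partial_{ij}h_n+b_n^i\partial_ih_n+c_nh_n=0\quad\text{on }\mathcal C\cap\{|\zeta|\ge1\}.\tag{4.6}$$
Here $a_n-I$, $|\zeta|b_n$ and $|\zeta|^2c_n$ tend to $0$ uniformly, together with their scale-invariant derivatives.

**Step 3. Choice of a blow-up point.** On $in+\overline{\mathcal C}$, put
$$D(\zeta)=\operatorname{Im}\zeta-n-\kappa|\operatorname{Re}\zeta| .$$
The function $D^{7/8}|h_n|$ vanishes on the boundary. For each large $n$ it tends to $0$ at infinity, by (4.2) and (4.4). It is not identically zero, since $X_n$ is a counterexample. So it attains a positive maximum.

Let $d_n$ and $\delta_n$ be the values of $D$ and $|h_n|$ at a maximum point. Write that point as $\zeta_n+id_n$, so that $D(\zeta_n)=0$. Introduce $\xi=x+iy$ and $\hat h_n$ by
$$\zeta=\zeta_n+d_n\xi,\qquad\hat h_n(\xi)=h_n(\zeta)/\delta_n .$$
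For $\xi\in\mathcal C$ we have $D(\zeta)\ge d_n(y-\kappa|x|)$ and $d_n|\xi|\le C|\zeta|$. The first inequality gives
$$|\hat h_n|\le(y-\kappa|x|)^{-7/8},\qquad|\hat h_n(i)|=1 .$$
The second shows that (4.6) keeps its form in the coordinate $\xi$. By Schauder estimates, $\hat h_n$ converges in $C^\infty_{\rm loc}(\mathcal C)$ to a function $h$ satisfying the hypotheses of Proposition 3.1.

From now on derivatives are taken in $\xi$. On $\operatorname{supp}\chi$ we have
$$|\hat h_n|+|\xi||\nabla\hat h_n|\le C|\xi|^{-7/8},\qquad|\nabla X_n|+|\nabla\nu_n|\le C/|\xi|.\tag{4.7}$$

In the coordinate $\xi$, the domain $S_n$ is a $3\pi$-sector with vertex $-\zeta_n/d_n$, with the points within distance $1/(nd_n)$ of the vertex removed. Note that $|\zeta_n|\ge n$. There are two cases.

- If $|\zeta_n|/d_n$ stays bounded, then $d_n\to\infty$, and the vertex converges to a point $\xi_0$ with $\operatorname{Im}\xi_0\le0$. Let $\Sigma$ be the corresponding model of type I.
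- If $|\zeta_n|/d_n\to\infty$, then $\operatorname{Im}\zeta_n/d_n\to\infty$. Both sheets then contain arbitrarily large disks about $\xi=0$. Let $\Sigma$ be the model of type II.

In either case each compact subset of $\Sigma$ embeds in $S_n$ for large $n$, preserving $\xi$ and the numbering of the sheets.

Let $s_n=|\partial_xX_n|$ at the point $\xi=i$ of the first sheet. Apply (4.3) with $r_n=1/d_n$ in the first case and $r_n=1/|\zeta_n|$ in the second. This gives
$$\nabla X_n/s_n\to\nabla X_\infty\ \text{ in }C^\infty_{\rm loc}(\Sigma),\qquad\nu_n\to e\ \text{ in }C^\infty_{\rm loc}(\mathcal C).$$
Here $X_\infty$ is a conformal immersion into a plane with unit normal $e$, and it depends only on $\xi$.

By (4.2), $s_n\to0$. By (4.4), $\delta_n|\nabla\hat h_n|=o(s_n)$ on compact subsets of $\mathcal C$. Since $h$ is not constant, it follows that $\delta_n/s_n\to0$.

**Step 4. Expansion of the integrand.** Write $\mathcal F_n(Y)=\int f_n(Y,\nabla Y)$. The integrand $f_n(x,A)$ is 2-homogeneous in $A$ and smooth where $A$ has rank two. On that set it converges smoothly to $|A_1\wedge A_2|$. Let
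$$\mathcal R_n(Y,V)=f_n(Y+V,\nabla Y+\nabla V)-f_n(Y,\nabla Y)-Df_n(Y,\nabla Y)[V,\nabla V].$$
We need two facts about this remainder.

**(T1)** If the singular values of $\nabla Y$ have ratio at most $2$, then
$$|\mathcal R_n(Y,V)|\le C\big(|\nabla V|^2+|V|^2|\nabla Y|^2\big).$$
When $|\nabla V|\le|\nabla Y|/10$, this is Taylor's theorem. Otherwise every term of $\mathcal R_n$ is $O(|\nabla V|^2)$.

**(T2)** Suppose that at some point $\nabla Y_n/s_n\to\nabla X_\infty$, $V_n=O(\delta_n)$ and $\nabla V_n/\delta_n\to e\otimes\alpha$. Then
$$\mathcal R_n(Y_n,V_n)/\delta_n^2\to|\alpha|^2/2 .$$
This follows from homogeneity, because $s_n\to0$ and $\delta_n/s_n\to0$. Indeed, if $X_\infty$ has conformal factor $\lambda$, the area element of $\nabla X_\infty+t\,e\otimes\alpha$ is $\lambda(\lambda^2+t^2|\alpha|^2)^{1/2}$.

**Step 5. Making the sheets coincide.** Let $k_n$ equal $\chi\hat h_n$ on the second sheet and $0$ elsewhere. Put
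$$V_n=-\delta_nk_n\nu_n,\qquad Y_n=X_n+V_n .$$
By (4.5), $Y_n$ takes the same values on the two sheets over $\mathcal C'$.

The first variation of $\mathcal F_n$ at $X_n$ vanishes on the compactly supported fields $\varphi_TV_n$. By (4.7), its integrand is $O(|\xi|^{-23/8})$ uniformly in $T$, so it also vanishes on $V_n$. By (T1) and (4.7), $|\mathcal R_n(X_n,V_n)|\le C\delta_n^2|\xi|^{-15/4}$ on $\operatorname{supp}\chi$. Dominated convergence and (T2) give
$$\mathcal F_n(Y_n)-\mathcal F_n(X_n)=\delta_n^2\Big(\frac12\int|\nabla k|^2+o(1)\Big).\tag{4.8}$$

**Step 6. Regluing and relaxing.** Take $b$ and $\psi$ from Proposition 3.1. Reglue $S_n$ crosswise along the ray $b+i[0,\infty)$. The map $Y_n$ descends to the reglued surface, with the same value of $\mathcal F_n$. For large $n$ it is a smooth immersion near the compact set $\operatorname{supp}\psi$. Put $Z_n=Y_n+\delta_n\psi e$. By (T1), (T2) and integration by parts,
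$$\mathcal F_n(Z_n)-\mathcal F_n(Y_n)=\delta_n\int\psi\,e\cdot\mathcal E_n(Y_n)+\delta_n^2\Big(\frac12\int|\nabla\psi|^2+o(1)\Big).\tag{4.9}$$

We have $\mathcal E_n(X_n)=0$ and $(Y_n-X_n)/\delta_n\to-ke$ smoothly on compact sets. Rescale the target by $1/s_n$ and use $\delta_n/s_n\to0$. This shows that $\mathcal E_n(Y_n)/\delta_n$ converges locally uniformly to the linearization at $X_\infty$ of the Euler–Lagrange operator of Euclidean area, applied to $-ke$.

By the computation in (T2), the $e$-component of this linearization sends $\phi e$ to $-\Delta\phi$. Hence $e\cdot\mathcal E_n(Y_n)/\delta_n\to\Delta k$. Adding (4.8) and (4.9) gives
$$\mathcal F_n(Z_n)-\mathcal F_n(X_n)=\delta_n^2\big(\mathcal I_b(\psi)+o(1)\big),$$
which is negative for large $n$.

The map $Z_n$ takes values in $B_1$ and has the boundary values of $X_n$. It is continuous on the completed reglued surface, with value $0$ at both points over $w=0$. It has finite energy and is locally Lipschitz in the interior except possibly at one point, so it lies in $W^{1,2}$. Lemma 4.1 turns it into an admissible competitor on $\overline S_n$ with the same value of $\mathcal F_n$. This contradicts the minimality of $X_n$. ∎

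## 5. Proofs of the theorems

*Proof of Theorem B.* Take $\varepsilon_0\le\varepsilon_1$ and apply Proposition 2.1. By Lemma 2.2, either (a) holds or $q\ge3$. In the latter case define, on a small sector $S_\rho$,
$$X(r,\theta)=u(z),\qquad z=r^{1/q}e^{i\theta/q}.$$
Then $X_w=\Psi(z)/q\neq0$. By (2.1),
$$|\nabla X_w|\le\frac{C_1\varepsilon}{rq\sin(\theta/q)}|X_w|\le\frac{C_1\varepsilon}{3r\sin(\theta/3)}|X_w|,$$
because $(\sin t)/t$ decreases on $(0,\pi)$. So (4.1) holds if $\varepsilon_0$ is small. Competitors for $X$ extend by $u$ to competitors on the half-disk, so $X$ inherits (H3).

Proposition 4.2 now applies. The images under $\Pi$ of the two sheets over $\{-1/w\in iR+\mathcal C\}$ give the sets $U_1$ and $U_2$.

To construct $v$, reglue along a vertical ray in $iR+\mathcal C$. The map $X\circ\Pi$ descends to $\widetilde S$, and it is not injective in any neighborhood of the interior branch point. Transplant it by Lemma 4.1 and extend it by $u$. Off a null set, the resulting map $v$ is $u$ composed with an orientation-preserving change of variables of bounded distortion. It therefore has all the properties in (b). ∎

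*Proof of Theorem A.* A least-area disk is a conformal harmonic map, and it is not constant on any open set. Its restriction to a small half-disk at $p$ satisfies (H1)–(H3) with $\omega=0$, after rescaling the domain. It remains to exclude alternative (b), which we do as in [Ga].

Suppose that (b) holds, and extend $v$ by $u$ to all of $\overline{\mathbb D}$. The pullback metric $v^*g$ has bounded distortion where it does not vanish. By the measurable Riemann mapping theorem [AB], there is a quasiconformal homeomorphism $\phi$ of $\overline{\mathbb D}$ such that $v\circ\phi$ is weakly conformal.

The map $v\circ\phi$ is continuous, lies in $W^{1,2}$, spans $\Gamma$, and has the same area as $u$. It is therefore a least-area disk. But it fails to be locally injective at an interior point, which contradicts the interior theorem. Hence (a) holds. ∎
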